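\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\partial}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title[Killing tensors and geodesic symmetries]
{Killing tensors and volume-preserving geodesic symmetries on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C25, 53C55, 53C35, 37J30}
\keywords{D'Atri space, Killing tensor, K\"ahler manifold, harmonic manifold}

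\begin{abstract}
We prove that a complete K\"ahler manifold with volume-preserving local geodesic symmetries is locally symmetric, provided that its universal covering has no Fano factor. The proof uses a rigidity property of Killing tensors, which also shows that they are parallel for every K\"ahler metric on a manifold of general type or on a compact simply connected Calabi--Yau manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a point $x$ of a connected Riemannian manifold $M$, denote by $s_x$ the local geodesic symmetry at $x$,
\[
   s_x(\exp_x v) = \exp_x(-v).
\]
The manifold is locally symmetric if all $s_x$ are isometries. It is called a D'Atri space if all $s_x$ preserve the Riemannian measure. This class was introduced by D'Atri and Nickerson in \cite{DN} and is surveyed in \cite{KPV}. It contains the naturally reductive homogeneous spaces. It also contains the harmonic manifolds, on which the volume density in normal coordinates depends only on the distance from the center.

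There are many nonsymmetric D'Atri spaces, and it is natural to ask whether one of them can be K\"ahler. Sekigawa and Vanhecke proved in \cite{SV} that a K\"ahler D'Atri space of complex dimension two is locally symmetric. To our knowledge, the question has remained open in every higher dimension, even for compact Ricci-flat manifolds.

More is known about harmonic manifolds. Szab\'o showed in \cite{Sz} that a compact simply connected harmonic manifold is a symmetric space of rank one. Damek and Ricci found in \cite{DR} noncompact homogeneous examples which are not symmetric, and Heber proved in \cite{He} that there are no further nonsymmetric homogeneous ones. Knieper showed in \cite{Kn} that a compact harmonic manifold with Gromov hyperbolic fundamental group is locally symmetric.

A symmetric covariant tensor $K$ on $M$ can be treated as a function on $TM$ which is polynomial on the fibers. It is a Killing tensor if
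\begin{equation}\label{E:killing}
   XK = 0,
\end{equation}
where $X$ is the generator of the geodesic flow. The D'Atri property says that a certain sequence of curvature polynomials satisfies (\ref{E:killing}). By a theorem of Bochner \cite{Bo}, a Killing tensor of degree one on a compact manifold of nonpositive Ricci curvature is parallel. The extensions to higher degree given in \cite{DS} and \cite{HMS} require nonpositive sectional curvature, so they do not apply to a nonflat Calabi--Yau metric. In a different direction, Kolokoltsov proved in \cite{Kol} that for any metric on a closed orientable surface of genus at least two the Killing tensors are multiples of powers of the metric.

In this paper we show that a complete K\"ahler D'Atri space is covered by a product
\begin{equation}\label{E:product}
   \C^k \times D \times F_1 \times \ldots \times F_l,
\end{equation}
where $D$ is a Hermitian symmetric space of noncompact type and the $F_i$ are K\"ahler--Einstein Fano manifolds (Theorem \ref{T:main}). This answers the question in all dimensions for complete manifolds of nonpositive Ricci curvature, and for all complete locally irreducible manifolds which are not Fano. No homogeneity and no condition on sectional curvature or conjugate points is assumed. We do not prove that the factors $F_i$ are symmetric, and this case of the question is left open.

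The main tool is that a Killing tensor on a K\"ahler manifold produces a holomorphic tensor with at least as many upper as lower indices. This gives a complete answer to a second question. Every Killing tensor is parallel on a compact Ricci-flat K\"ahler manifold, and the same holds for an arbitrary K\"ahler metric on a manifold of general type or on a compact simply connected manifold with $c_1=0$ (Theorem \ref{T:compact}). In particular, no K\"ahler metric on a K3 surface has a polynomial integral independent of the energy.

The decomposition of $X$ used below goes back, for surfaces, to Guillemin and Kazhdan \cite{GK}, and passing to the leading component of an integral is Kolokoltsov's idea. The vanishing theorems for holomorphic tensors are those of Bochner and Kobayashi \cite{Kob}. Sections \ref{S:field} and \ref{S:limits} deal with the harmonic factors left over by this argument. They start from Nikolayevsky's observation in \cite{Ni} that the translates of the volume density span a finite-dimensional space, and they end with Heber's theorem.

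\section{The volume density of a D'Atri space}\label{S:density}

Let $M$ have real dimension $m+1$, and let $\phi_t$ be its geodesic flow. Given a unit vector $v$, we identify the normal spaces along the geodesic $\gamma_v$ with $v^\perp$ by parallel transport. We write $R_v(t) = R(\cdot,\dot\gamma_v)\dot\gamma_v$ for the Jacobi operator and set $R_v := R_v(0)$. Denote by $A_v$ and $C_v$ the solutions of $Y'' + R_v(t) Y = 0$ with
\[
   A_v(0)=0, \quad A_v'(0)=1, \quad C_v(0)=1, \quad C_v'(0)=0.
\]
The volume density is $\theta(v,t) := \det A_v(t)$. The manifold is a D'Atri space if $\theta(-v,t)=\theta(v,t)$ for small $t$, and it is harmonic if $\theta(v,t)$ does not depend on $v$. The constancy of the Wronskian gives, on any manifold,
\begin{equation}\label{E:sym}
   \theta(-\phi_t v, t) = \theta(v,t).
\end{equation}
There is a Taylor expansion
\[
   \log \frac{\theta(v,t)}{t^m} \sim \sum_{k \geq 2} L_k(v)\, t^k,
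\]
where $L_k$ is a symmetric $k$-tensor given by a universal polynomial in $R$ and its covariant derivatives. We have $L_2 = -\frac{1}{6}\Ric$. On an Einstein manifold $L_3=0$ and
\[
   L_4(v) = -\frac{1}{180}\tr R_v^2.
\]
An Einstein metric is real analytic in normal coordinates (see \cite{DK}).

We call a tensor \emph{bounded} if it and all its covariant derivatives have bounded norms. The following lemma is known (see \cite{KPV} and \cite{CH}), but we include the short proof.

\begin{lemma}\label{L:datri}
On a D'Atri space every $L_k$ is a Killing tensor. On a complete Einstein D'Atri space the function $|R|$ is constant and the tensor $R$ is bounded.
\end{lemma}
\begin{proof}
By (\ref{E:sym}), we have $\theta(\phi_t v,t) = \theta(v,t)$ for small $t$. If $k$ is the least index with $XL_k \not\equiv 0$, then the coefficient of $t^{k+1}$ in
\[
   \log \theta(\phi_t v,t) - \log\theta(v,t)
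\]
is $XL_k(v)$, which is a contradiction.

For small $r$, the derivative of $\vol B(x,r)$ with respect to $x$ in a direction $w$ is the integral of $\langle v,w\rangle\, \theta(v,r)$ over the unit sphere of $T_xM$. It vanishes because $\theta$ is even in $v$. Hence the spherical mean of $\theta(\cdot,r)$ is locally independent of $x$. In the Einstein case it follows that the mean of $\tr R_v^2$ is constant. This mean is a positive multiple of $\frac{3}{2}|R|^2 + |\Ric|^2$ (see \cite{Gr}), so $|R|$ is constant. On a complete Einstein manifold a bound on $|R|$ implies bounds on all $|\nabla^k R|$, by the standard interior estimates applied on tangent balls of a fixed radius.
\end{proof}

We will use the theorem of Berger and Simons \cite{Si} in the following form: if $M$ is locally irreducible and not locally symmetric, then its holonomy group is transitive on the unit sphere. On such a manifold every parallel symmetric tensor is constant on the unit sphere bundle.

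\section{Killing tensors on a K\"ahler manifold}

Let $(M,g,J)$ be a K\"ahler manifold with holomorphic tangent bundle $T$ and cotangent bundle $\Omega$. We write $\nabla = \nabla' + \nabla''$ for the decomposition of the Levi-Civita connection into types. The curvature is of type $(1,1)$, so the derivatives in holomorphic directions commute on all tensors.

Writing $v = \xi + \bar\xi$ with $\xi \in T$, we decompose a symmetric $k$-tensor as
\[
   K = \sum_{p+q=k} K^{p,q},
\]
where $K^{p,q}$ has degree $p$ in $\xi$ and degree $q$ in $\bar\xi$. Accordingly, $X = X' + X''$, where $X'K = (\nabla_\xi K)(v)$ raises $p$ by one and $X''$ raises $q$ by one.

\begin{lemma}\label{L:finite}
If a symmetric tensor $K$ of bidegree $(p,q)$ satisfies $X'K=0$, then $(\nabla')^{p+1}K=0$.
\end{lemma}
\begin{proof}
The tensor $(\nabla')^l K$ is symmetric in its $l$ derivative indices. At a given point, and with $\bar\xi$ regarded as a parameter, it is therefore determined by the polynomial
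\[
   f_l(\eta,\xi) := (\nabla^l_{\eta,\ldots,\eta}K)(\xi,\bar\xi)
\]
of degree $l$ in $\eta \in T$ and degree $p$ in $\xi$. Differentiating the equation $X'K=0$ a total of $l-1$ times in the direction $\eta$, we obtain
\[
   \sum_i \xi^i \frac{\p f_l}{\p \eta^i} = 0.
\]
The operators $\sum \xi^i \p/\p\eta^i$ and $\sum \eta^i \p/\p\xi^i$ generate an action of $\mathfrak{sl}_2$ on the finite-dimensional space of homogeneous polynomials of degree $l+p$ in $(\eta,\xi)$. The polynomial $f_l$ has weight $p-l$ and is annihilated by the raising operator. Hence $f_l=0$ for $l>p$.
\end{proof}

Let $K$ be a nonzero real Killing tensor, and let $K^{p,q}$ be its nonzero component with the largest $p$. Since $K$ is real, $p \geq q$. The component of (\ref{E:killing}) of bidegree $(p+1,q)$ reads $X'K^{p,q}=0$. By Lemma \ref{L:finite}, there is a largest $j \geq 0$ such that
\[
   U := (\nabla')^j K^{p,q}
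\]
is not identically zero. Then $\nabla' U=0$. Conjugating $U$ and raising its barred indices with the metric, we get a nonzero \emph{holomorphic} section
\begin{equation}\label{E:sigma}
   \sigma \in H^0\left(M,\ T^{\otimes (p+j)} \otimes \Omega^{\otimes q}\right), \qquad p+j \geq q.
\end{equation}

\begin{lemma}\label{L:equal}
If $p=q$ and $j=0$, then $K$ is parallel.
\end{lemma}
\begin{proof}
In this case $K = K^{p,p}$ and $\nabla' K=0$. Conjugation gives $\nabla''K=0$.
\end{proof}

If $\Ric = \lambda g$, the Bochner formula for the section (\ref{E:sigma}) takes the form
\begin{equation}\label{E:bochner}
   \tfrac{1}{2}\Delta |U|^2 = |\nabla U|^2 - (p+j-q)\lambda |U|^2
\end{equation}
(see \cite{Kob}).

\begin{proposition}\label{P:parallel}
Let $M$ be a complete K\"ahler manifold with $\Ric = \lambda g$, and let $K$ be a bounded real Killing tensor. Then $K$ is parallel in each of the following cases:
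\begin{enumerate}[(i)]
\item $\lambda<0$;
\item $\lambda=0$ and $K$ has bidegree $(p,p)$;
\item $\lambda=0$ and $M$ is compact.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume that $K \neq 0$. In case (i), suppose that $p+j>q$. Then (\ref{E:bochner}) gives $\Delta |U|^2 \geq c|U|^2$ with $c>0$. Since $|U|$ is bounded, the maximum principle of Omori and Yau \cite{Y} gives $U=0$, a contradiction. Thus $p=q$ and $j=0$, and Lemma \ref{L:equal} applies.

Now let $\lambda=0$. We claim that $j=0$. Otherwise $U=\nabla' U_1$ with $U_1$ bounded. Fix $x \in M$ and $\rho \geq 1$, and set $V := \vol B(x,2\rho)$. Let $\chi$ be a Lipschitz function with values in $[0,1]$ which equals $1$ on $B(x,\rho)$, vanishes outside $B(x,2\rho)$, and satisfies $|\nabla\chi| \leq 1/\rho$. Integrating (\ref{E:bochner}) against $\chi$, we get
\[
   \int \chi |\nabla U|^2 \leq \frac{CV}{\rho},
\]
where $C$ denotes constants independent of $\rho$. A second integration by parts gives
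\[
   \int \chi |U|^2 = \int \chi \langle \nabla' U_1, U\rangle
   \leq C\int \chi |\nabla U| + \frac{CV}{\rho} \leq \frac{CV}{\sqrt{\rho}}.
\]
By the Bishop--Gromov inequality, the average of $|U|^2$ over $B(x,\rho)$ tends to zero as $\rho \to \infty$. The function $|U|^2$ is subharmonic, so the mean value inequality of Li and Schoen \cite{LS} yields $U(x)=0$. As $x$ is arbitrary, this contradicts the choice of $j$.

Case (ii) now follows from Lemma \ref{L:equal}. In case (iii), integration of (\ref{E:bochner}) shows that $U=K^{p,q}$ is parallel. If $p>q$, we subtract $K^{p,q}$ and its conjugate from $K$ and proceed by induction on $p$.
\end{proof}

\section{K\"ahler metrics which are not Einstein}

The existence of the section (\ref{E:sigma}) is a condition on the complex manifold alone. We use this to remove the Einstein condition in the compact case. The results of this section are not needed in the later ones.

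\begin{theorem}\label{T:compact}
Every Killing tensor on a compact connected K\"ahler manifold $(M,g)$ is parallel in each of the following cases:
\begin{enumerate}[(i)]
\item $g$ is Ricci-flat;
\item $M$ is of general type;
\item the real first Chern class of $M$ vanishes and $\pi_1(M)$ is finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Case (i) is contained in Proposition \ref{P:parallel}. In the other two cases we show that $p=q$ and $j=0$ in (\ref{E:sigma}), and then apply Lemma \ref{L:equal}.

In case (ii) the manifold $M$ is projective and has a canonical model $Z$ by \cite{BCHM}. The variety $Z$ has canonical singularities and $K_Z$ is ample. An open subset of $Z$ whose complement has codimension at least two is isomorphic to an open subset of $M$. Hence $\sigma$ defines a nonzero section of the reflexive hull of $T_Z^{\otimes(p+j)} \otimes \Omega_Z^{\otimes q}$. Guenancia proved in \cite{Gu} that the tangent sheaf of a log canonical variety with ample canonical class is semistable with respect to that class. Semistability is preserved by duals and reflexive tensor products. So our sheaf is semistable, and its slope is $p+j-q$ times the negative slope of $T_Z$. A semistable sheaf of negative slope has no sections, whence $p+j=q$.

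In case (iii) we may assume that $M$ is simply connected. Let $\omega$ be the K\"ahler form of $g$. By Yau's theorem there is a Ricci-flat metric $g^0$ with K\"ahler form $\omega + i\p\bar\p\varphi$. Every holomorphic tensor is $g^0$-parallel by the Bochner formula.

Suppose that $j \geq 1$. Let $\sigma_1$ be the smooth section of
\[
   E := T^{\otimes(p+j-1)}\otimes\Omega^{\otimes q}
\]
obtained from $(\nabla')^{j-1}K^{p,q}$ by conjugating and raising the barred indices. Write $\sigma = \p_k \otimes \sigma^k$, where $k$ is the index of the last derivative and the $\sigma^k$ are local holomorphic sections of $E$. Then $\bar\p\sigma_1 = g_{k\bar l}\,\sigma^k d\bar z^l$, and therefore
\[
   g^0_{k\bar l}\,\sigma^k d\bar z^l = \bar\p\left(\sigma_1 + \sigma^k \p_k\varphi\right).
\]
The left-hand side is a $g^0$-parallel $E$-valued form, so it is harmonic. Being exact, it vanishes. Thus $\sigma=0$, a contradiction.

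Hence $j=0$, and $\sigma$ is a nonzero $g^0$-parallel homomorphism $S^qT \to S^pT$. The holonomy group of $g^0$ is a product of groups $SU(n_i)$ with $n_i \geq 2$ and groups $Sp(n_i)$, acting on $T = \bigoplus T_i$ by their standard representations (see \cite{Be}). For each factor, the representations $S^aT_i$ with $a \geq 0$ are irreducible and of distinct dimensions. Therefore $S^pT$ and $S^qT$ have a common constituent only if $p=q$.
\end{proof}

The theorem of Berger and Simons gives the following consequence.

\begin{corollary}
If, in addition, $g$ is locally irreducible and not locally symmetric, then every first integral of its geodesic flow which is polynomial in the velocities is a polynomial in the energy.
\end{corollary}

The condition on $\pi_1(M)$ in case (iii) cannot be dropped, because Liouville metrics on an elliptic curve have nonparallel Killing tensors of degree two.

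\section{The field $\A$}\label{S:field}

In this section and the next, $M$ is a complete, simply connected, noncompact, nonflat harmonic manifold of dimension $m+1$. It is Einstein and has no conjugate points (see \cite{Bes}). Thus every exponential map is a diffeomorphism, and the density $\theta = \theta(t)$ is an analytic function which is positive for $t>0$. The tensor $R$ is bounded by Lemma \ref{L:datri}.

Fix $x \in M$ and let $\Sigma$ be the unit sphere of $T_xM$. For $v \in \Sigma$ and $t>0$ set
\[
   S_v(t) := A_v(t)^{-1}C_v(t).
\]
The Wronskian relations show that $S_v(t)$ is symmetric and that
\begin{equation}\label{E:sprime}
   S_v'(t) = -\left(A_v(t)^* A_v(t)\right)^{-1}.
\end{equation}
We extend $S_v(t)$ to $T_xM$ by letting it annihilate $v$. Determinants are still taken on $v^\perp$.

\begin{lemma}\label{L:unique}
The operator $S=S_v(t)$ is the only symmetric operator on $v^\perp$ such that, for all $s$,
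\begin{equation}\label{E:det}
   \det\left(C_v(s) - A_v(s)S\right) = \frac{\theta(t-s)}{\theta(t)}.
\end{equation}
\end{lemma}
\begin{proof}
The Jacobi tensor $C_v(s) - A_v(s)S_v(t)$ vanishes at $s=t$, so its determinant is a constant multiple of $\theta(t-s)$. Setting $s=0$ gives (\ref{E:det}).

Conversely, let a symmetric $S$ satisfy (\ref{E:det}). Then $\det(S_v(s)-S)$ has a zero of order $m$ at $s=t$. Let $N$ be the kernel of $S_v(t)-S$. By (\ref{E:sprime}), the form $S_v'(t)$ is definite, so its restriction to $N$ is nondegenerate. The block decomposition with respect to $N \oplus N^\perp$ shows that the order of the zero is exactly $\dim N$. Hence $\dim N = m$.
\end{proof}

As a function of $s$, the left-hand side of (\ref{E:det}) is a linear combination of the minors of the matrix $(C_v(s), A_v(s))$. So the translates of $\theta$ span a finite-dimensional space, and $\theta$ satisfies a linear differential equation with constant coefficients, of some order $d$. This is the result of \cite{Ni} mentioned in the introduction. We set
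\[
   \tau(t) := \left(\theta(t),\theta'(t),\ldots,\theta^{(d-1)}(t)\right)
\]
and denote by $\E$ the field generated over $\R$ by the components of $\tau$. It is closed under $d/dt$.

Consider the field of fractions of the ring of analytic functions on $\Sigma\times(0,\infty)$. Let $\A$ be its subfield of elements which are algebraic over $\R(v,\tau(t))$. A derivation that preserves a field of characteristic zero preserves its relative algebraic closure. Thus $\A$ is closed under $\p/\p t$ and under the partial derivatives in stereographic coordinates on $\Sigma$.

By a \emph{scalar invariant} we mean a complete contraction of a tensor product of covariant derivatives of $R$. There are countably many of them, and they are bounded on $M$. We identify a function $f$ on $M$ with the function $f(\gamma_v(t))$ on $\Sigma\times(0,\infty)$.

\begin{proposition}\label{P:field}
The field $\A$ contains all scalar invariants. It also contains $\langle K,K'\rangle$ and $\langle\nabla K,\nabla K'\rangle$ for any Killing vector fields $K,K'$ on $M$.
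\end{proposition}
\begin{proof}
The Taylor coefficients of $A_v(s)$ and $C_v(s)$ at $s=0$ are polynomial in $v$. Therefore (\ref{E:det}) is equivalent to a system
\[
   \theta(t)\,P_i(v,S) = \ell_i(\tau(t)), \qquad i \geq 0,
\]
where the $P_i$ are polynomials and the $\ell_i$ are linear forms.

Let $\Theta \subset \R^d$ be the Zariski closure of $\tau((0,\infty))$. The system defines a real algebraic set of triples $(v,\tau,S)$ with $(v,\tau) \in \Sigma\times \Theta$. Let $Z$ be the part of this set lying over the pairs $(v,\tau)$ for which the solution $S$ is unique. The set $Z$ is semialgebraic and projects injectively to $\Sigma\times \Theta$. Hence its Zariski closure has dimension at most $m+\dim \Theta$ (see \cite[Section 2.8]{BCR}). By Lemma \ref{L:unique}, all triples $(v,\tau(t),S_v(t))$ lie in $Z$. So their components generate a field of transcendence degree at most $m+\dim \Theta$, which is the transcendence degree of $\R(v,\tau(t))$. Thus the entries of $S_v(t)$ belong to $\A$.

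By (\ref{E:sprime}), the metric in polar coordinates is
\[
   dt^2 - \left\langle S_v'(t)^{-1}dv, dv\right\rangle.
\]
Its components lie in $\A$, and hence so do the scalar invariants. A Killing field $K$ restricts to a Jacobi field along each $\gamma_v$. In polar coordinates it is therefore given by
\[
   \langle K(x),v\rangle\,\frac{\p}{\p t} + \left(S_v(t)K(x) + \nabla_v K\right),
\]
where the second summand is a tangent vector to $\Sigma$ at $v$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{L:var}
Let $f \in \A$ be analytic on $\Sigma\times(0,\infty)$.
\begin{enumerate}[(i)]
\item For every $v \in \Sigma$ the function $f(v,\cdot)$ is algebraic over $\E$.
\item If $\sup|f| < \infty$, then $\int_\Sigma |d_v f(v,t)|\,dv$ is bounded uniformly in $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have a relation $\sum_i a_i(v,t)f^i=0$, where the $a_i$ are polynomials in $v$ and $\tau(t)$, of degree at most $e$ in $v$, which do not all vanish identically on $\Sigma\times(0,\infty)$.

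For (i), choose a great circle $v(\epsilon)$ with $v(0)=v$ over which the $a_i$ do not all vanish identically. Divide the relation by the highest common power of $\epsilon$ and set $\epsilon=0$. This gives a nontrivial relation with coefficients in $\E$.

For (ii), note that for all $t$ outside a discrete set, and for almost every great circle, some $a_i(\cdot,t)$ is not identically zero on that circle. Then $\sum a_i(v,t)c^i$ is a nonzero trigonometric polynomial of degree at most $e$ for all but finitely many $c \in \R$. Hence $f(\cdot,t)$ takes almost every value at most $2e$ times on the circle, and its total variation there is at most $4e\sup|f|$. Averaging over the great circles gives the required bound. It extends to all $t$ by continuity.
\end{proof}

\section{Limits at infinity}\label{S:limits}

Set $H := \theta'/\theta$. The terms linear in $s$ in (\ref{E:det}) give $\tr S_v(t) = H(t)$. By (\ref{E:sprime}),
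\begin{equation}\label{E:ainv}
   \|A_v(t)^{-1}\|^2 \leq -H'(t).
\end{equation}
Thus $H$ decreases to a limit $h$. We have $h>0$, since a complete simply connected noncompact harmonic manifold of subexponential volume growth is flat (see \cite{RS} and \cite{Ni}).

The curvature tensor of $M$ is bounded and its injectivity radius is infinite. So every sequence of pointed manifolds $(M,p_i)$ has a smoothly convergent subsequence. We call the resulting manifold a \emph{limit} of $M$. It is again complete, simply connected, noncompact and harmonic, with the same $\theta$, the same Einstein constant and the same $|R|$. It is K\"ahler if $M$ is.

\begin{proposition}\label{P:limit}
There exist a limit $N$ of $M$ and an analytic function $b$ on $N$ such that $|\nabla b|=1$, $\Delta b=h$, and every scalar invariant of $N$ is a function of $b$.
\end{proposition}
\begin{proof}
Let $r$ be the distance from $x$, and enumerate the scalar invariants as $I_1,I_2,\ldots$. By Lemma \ref{L:var} and (\ref{E:ainv}), there are numbers $\epsilon_k>0$ such that the function
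\[
   \Phi := \sum_k \epsilon_k\,|dI_k\wedge dr|
\]
satisfies $\int_\Sigma \Phi(\gamma_v(t))\,dv \leq \sqrt{-H'(t)}$. As $\theta$ is increasing,
\[
   \int_{\rho \leq r \leq \rho+3}\Phi \leq \theta(\rho+3)\sqrt{3\,(H(\rho)-H(\rho+3))} = o(\theta(\rho)),
   \qquad \rho\to\infty.
\]
The shell $\rho+1 \leq r \leq \rho+2$ has volume at least $\vol(\Sigma)\theta(\rho)$, and all unit balls have the same volume. By Fubini's theorem, this shell contains a point $p_\rho$ such that the integral of $\Phi$ over $B(p_\rho,1)$ tends to zero.

Let $(N,p)$ be a limit of $(M,p_\rho)$. The functions $r - r(p_\rho)$ have unit gradient, and their Laplacians $H(r)$ tend to $h$ locally uniformly. By elliptic estimates, a subsequence converges in $C^1_{\mathrm{loc}}$ to a function $b$ with $|\nabla b|=1$ and $\Delta b=h$. This function is analytic. We have $dI_k\wedge db=0$ on $B(p,1)$, and hence on all of $N$. The flow of $\nabla b$ identifies $N$ with $b^{-1}(0)\times\R$. So the level sets of $b$ are connected, and each $I_k$ is constant on them.
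\end{proof}

We will use two results on Killing vector fields. Console and Olmos proved in \cite{CO}, extending \cite{PTV}, that on an open dense subset of a Riemannian manifold the local Killing fields span the tangent spaces to the common level sets of the scalar invariants. By a theorem of Nomizu \cite{No}, a local Killing field on a simply connected analytic manifold extends globally. In particular, a complete simply connected analytic manifold with constant scalar invariants is homogeneous.

\begin{lemma}\label{L:exp}
If some scalar invariant of $N$ is not constant, then $e^{2hb}$ belongs to the field $\A$ associated with any point of $N$.
\end{lemma}
\begin{proof}
Let $G$ be the identity component of the isometry group of $N$. It preserves a nonconstant analytic function of $b$, and hence it preserves $b$. By the results just quoted, some orbit of $G$ is open in a level set of $b$. Orbits are closed, level sets are connected, and $G$ commutes with the flow of $\nabla b$. Therefore every level set is an orbit.

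Let $K_1,\ldots,K_{m+k}$ be a basis of the Lie algebra $\mathfrak g$ of Killing fields. Each isotropy algebra $\mathfrak k_y$ has dimension $k$. Consider the coefficient of $\epsilon^k$ in
\[
   \det\left(\langle K_\alpha,K_\beta\rangle + \epsilon\langle\nabla K_\alpha,\nabla K_\beta\rangle\right).
\]
To evaluate it at $y$, make a unimodular change of basis so that $k$ of the basis elements span $\mathfrak k_y$. The coefficient is then the Gram determinant of the derivatives of these $k$ fields at $y$, multiplied by the Gram determinant of the values of the other $m$ fields. So it equals $u(y)^2$ for a positive analytic function $u$. By Proposition \ref{P:field}, $u^2 \in \A$. It remains to show that $u$ is a constant multiple of $e^{hb}$.

We have $u(gy) = |\det\Ad g|^{-1}u(y)$ for $g \in G$, so the vector field $Y := \nabla\log u$ is $G$-invariant. Let $W$ be any $G$-invariant vector field for which $Wb$ is constant. Its flow $\psi_s$ preserves every Killing field. Hence $\mathfrak k_{\psi_s y} = \mathfrak k_y$, and $d\psi_s$ intertwines the two isotropy representations. The first Gram determinant has entries $-\tr(\nabla K_\alpha \circ \nabla K_\beta)$ and is therefore unchanged by $\psi_s$. The second is multiplied by the square of the Jacobian of $\psi_s$ along the level set. This equals the full Jacobian, because $b\circ\psi_s - b$ is constant and $|\nabla b|=1$. Thus
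\[
   \dv W = \langle W,Y\rangle.
\]
Taking $W=\nabla b$, we get $\langle\nabla b,Y\rangle = h$. We may then take $W=Y$ and obtain $\dv Y=|Y|^2$. This says that $1/u$ is a harmonic function.

On a harmonic manifold, a harmonic function $f$ equals its mean over every sphere and every ball. If $f>0$, differentiating the mean over a ball of radius $\rho$ with respect to its center gives
\[
   |\nabla f| \leq \frac{\theta(\rho)}{\int_0^\rho\theta}\, f.
\]
Letting $\rho\to\infty$, we get $|\nabla\log f| \leq h$. Hence $|Y| \leq h$. Together with $\langle\nabla b,Y\rangle=h$, this gives $Y=h\nabla b$.
\end{proof}

The next step uses a theorem of Ax \cite{Ax}: if analytic functions $y_1,\ldots,y_l$ of one variable are linearly independent over $\Q$ modulo constants, then
\[
   \C(y_1,\ldots,y_l,e^{y_1},\ldots,e^{y_l})
\]
has transcendence degree at least $l+1$ over $\C$.

\begin{proposition}\label{P:homog}
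Some limit of $N$ is homogeneous.
\end{proposition}
\begin{proof}
We may assume that Lemma \ref{L:exp} applies, since otherwise $N$ itself is homogeneous. Let $I=B(b)$ be a scalar invariant. We will show that $B(t)$ converges as $t\to\infty$.

The function $\theta$ is an exponential polynomial. Let $\mu_1,\ldots,\mu_l$ be a basis of the $\Q$-span of its exponents and $h$. The field
\[
   \F := \C\left(t,e^{\mu_1t},\ldots,e^{\mu_lt}\right)
\]
has transcendence degree $l+1$, and both $e^{ht}$ and the elements of $\E$ are algebraic over it. Applying Lemma \ref{L:var} to a gradient line of $b$, we see that $B(t)$ is algebraic over $\F$.

Since $\Delta b\neq0$, there is a geodesic $\gamma$ for which $\beta(t) := b(\gamma(t))$ is not an affine function. The $2l$ functions $\mu_it$ and $\mu_i\beta$ are then linearly independent over $\Q$ modulo constants. By Ax's theorem, the field
\[
   \F' := \F\left(\beta,e^{\mu_1\beta},\ldots,e^{\mu_l\beta}\right)
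\]
has transcendence degree at least $2l+1$.

Suppose that $e^{ht}$ and $B(t)$ are algebraically independent over $\C$. Complete them by $l-1$ further functions to a transcendence basis of $\F(e^{ht},B)$, and substitute $\beta$ for $t$. By Lemmas \ref{L:var} and \ref{L:exp}, the functions $e^{h\beta}$ and $B(\beta)$ are algebraic over $\F$. Hence $\F'$ has transcendence degree at most $(l+1)+(l-1)=2l$, a contradiction.

Thus $B(t)$ is an algebraic function of $e^{ht}$. Being bounded, it converges as $t\to\infty$. On a limit of $(N,p_i)$ with $b(p_i)\to\infty$ all scalar invariants are therefore constant, and this limit is homogeneous.
\end{proof}

\begin{corollary}\label{C:harm}
If $M$ is K\"ahler, then it is a complex hyperbolic space.
\end{corollary}
\begin{proof}
Let $N'$ be the homogeneous limit given by Proposition \ref{P:homog}. By Heber's theorem \cite{He}, a simply connected, noncompact, nonflat homogeneous harmonic manifold is, up to scale, a real hyperbolic space or a Damek--Ricci space. The latter class includes the other noncompact symmetric spaces of rank one. Thus $N'$ is a Lie group with a left-invariant metric and Lie algebra
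\[
   \R a\oplus\mathfrak n, \qquad \mathfrak n=\mathfrak v\oplus\mathfrak z.
\]
Here $\mathfrak z\neq0$ is central in $\mathfrak n$, and $\mathrm{ad}\,a$ acts by $\frac12$ on $\mathfrak v$ and by $1$ on $\mathfrak z$. The real hyperbolic spaces correspond to $\mathfrak v=0$, and the complex hyperbolic ones to $\dim\mathfrak z=1$.

The Ricci tensor of $N'$ is nondegenerate, so $N'$ has only finitely many parallel orthogonal complex structures. Its K\"ahler form $\omega$ is therefore left-invariant. Let $z \in \mathfrak z$, and let $y \in \mathfrak n$ be an eigenvector of $\mathrm{ad}\,a$ with eigenvalue $c$. The equation $d\omega(a,z,y)=0$ reads $(1+c)\,\omega(z,y)=0$. Hence $\mathfrak z$ is $\omega$-orthogonal to the hyperplane $\mathfrak n$. So $\dim\mathfrak z=1$, and $N'$ is complex hyperbolic.

On a K\"ahler--Einstein manifold we have
\[
   |R|^2=|R_0|^2+|R-R_0|^2,
\]
where $R_0$ is the tensor of constant holomorphic sectional curvature with the same Einstein constant. The manifolds $M$ and $N'$ have the same Einstein constant and the same constant $|R|$. Therefore $R=R_0$ on $M$.
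\end{proof}

\section{K\"ahler D'Atri spaces}

\begin{lemma}\label{L:ricci}
The Ricci tensor of a K\"ahler D'Atri space is parallel.
\end{lemma}
\begin{proof}
By Lemma \ref{L:datri}, $\Ric=-6L_2$ is a Killing tensor. It has bidegree $(1,1)$, so $X'\Ric=0$, which means that $\nabla_k\Ric_{i\bar l}$ is skew in $k$ and $i$. It is also symmetric in these indices, because the Ricci form is closed. Thus $\nabla'\Ric=0$, and conjugation gives $\nabla''\Ric=0$.
\end{proof}

\begin{proposition}\label{P:irred}
Let $M$ be a complete, simply connected, irreducible K\"ahler D'Atri space with $\Ric=\lambda g$ and $\lambda\leq0$. Then $\lambda<0$ and $M$ is a Hermitian symmetric space.
\end{proposition}
\begin{proof}
An irreducible symmetric space is not Ricci-flat, so it suffices to show that $M$ is symmetric. Suppose that it is not. Then its holonomy group is transitive on the unit sphere. By Lemma \ref{L:datri}, all $L_k$ are bounded Killing tensors.

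Let $\lambda<0$. By Proposition \ref{P:parallel}(i), the $L_k$ are parallel, and hence constant on the unit sphere bundle. Since the metric is analytic, $M$ is harmonic. It is noncompact, because by Szab\'o's theorem \cite{Sz} a compact simply connected harmonic manifold is a symmetric space of rank one. By Corollary \ref{C:harm}, $M$ is complex hyperbolic, a contradiction.

Let $\lambda=0$. The curvature tensor of a K\"ahler metric is invariant under the rotations $e^{\alpha J}$, so $L_4$ has bidegree $(2,2)$. It is parallel by Proposition \ref{P:parallel}(ii). Hence $\tr R_v^2$ is constant on the unit sphere bundle. This constant is positive, as $M$ is not flat.

We claim that $M$ is compact. Otherwise it contains a ray $\gamma_v$, and $\theta(v,t)\neq0$ for all $t>0$. Since the $L_k$ are Killing tensors and the metric is analytic,
\[
   \theta(\phi_sv,t)=\theta(v,t)
\]
for all $s$ and $t$. Thus the whole geodesic $\gamma_v$ is free of conjugate points. It follows that the Riccati equation $P'+P^2+R_v(t)=0$ has a symmetric solution defined on all of $\R$. Its trace satisfies
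\[
   (\tr P)' = -\tr P^2 \leq -\frac{(\tr P)^2}{m}.
\]
A solution of this inequality on the whole line vanishes identically. Therefore $P=0$ and $R_v=0$, which contradicts $\tr R_v^2>0$.

So $M$ is compact, and Proposition \ref{P:parallel}(iii) shows that all $L_k$ are parallel. As before, $M$ is harmonic. It is then symmetric by Szab\'o's theorem, which is again a contradiction.
\end{proof}

\begin{theorem}\label{T:main}
Let $M$ be a complete connected K\"ahler manifold whose local geodesic symmetries preserve volume. Then the universal covering of $M$ is holomorphically isometric to a product (\ref{E:product}), where $D$ is a Hermitian symmetric space of noncompact type or a point, $k,l \geq 0$, and the $F_i$ are compact irreducible K\"ahler--Einstein D'Atri spaces of positive Ricci curvature. In particular, $M$ is locally symmetric in each of the following cases:
\begin{enumerate}[(i)]
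\item its Ricci curvature is nonpositive;
\item it contains no rational curve;
\item it is locally irreducible and is not a Fano manifold.
\end{enumerate}
\end{theorem}
\begin{proof}
The de Rham decomposition of the universal covering consists of a flat factor $\C^k$ and irreducible K\"ahler factors. For a vector tangent to a factor, the volume density of the product is that of the factor multiplied by a power of $t$. So each factor is a D'Atri space. By Lemma \ref{L:ricci}, each irreducible factor is Einstein. Those with nonpositive Einstein constant are Hermitian symmetric spaces of noncompact type, by Proposition \ref{P:irred}. The others are compact by Myers' theorem, and hence Fano.

A factor $F_i$ has positive Ricci curvature, and by Mori's theorem it contains a rational curve. Thus $l=0$ in cases (i) and (ii). In case (iii), if $l>0$, then $M$ is a finite unramified quotient of $F_1$ and is itself Fano. Hence $l=0$ in this case as well.
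\end{proof}

\end{document}
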